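\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfc}{\mathsf c}

\begin{document}
\title[The 3-state Potts model in any genus]{The 3-state Potts model on cubic maps of any genus:\\ scaling limit and string equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z_{g,n}(\nu)$ count rooted cubic maps of genus $g$ with $2n$ vertices coloured in $3$ colours, with a weight $\nu$ per monochromatic edge. Bousquet-M\'elou and Notarantonio recently determined its asymptotic behaviour for $g=0$, and found a critical point at $\nu_c=1+\sqrt{47}$.

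We determine this behaviour in every genus, and across the phase transition. In the window $\nu-\nu_c=O(n^{-2/5})$, the normalized partition function converges to an entire function. The limits, for all genera together, are encoded by one explicit differential equation of order $8$, the \emph{string equation} of the model. At $\nu_c$ the polynomial correction is $n^{11(g-1)/5}$, with a constant that we prove to be positive for all $g$. For other values of $\nu$ it is $n^{5(g-1)/2}$, and the constants are those of the first Painlev\'e equation, multiplied by $3^g$ in the ordered phase. It follows that the complex zeros of $Z_{g,n}$ approach $\nu_c$ at the exact rate $n^{-2/5}$.
\end{abstract}
\maketitle

\section{Introduction and main results}

A map is a connected multigraph drawn on a closed oriented surface in such a way that all faces are discs. Bender and Canfield~\cite{BC} showed that the number of rooted maps of genus $g$ and size $n$ grows like an exponential times $n^{5(g-1)/2}$. In theoretical physics, where maps model two-dimensional quantum gravity, it was discovered that the constants in these estimates are all governed by a single differential equation, the first Painlev\'e equation; see~\cite{DGZ,BGR}.

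When the maps carry a critical model of statistical mechanics, both the exponent and the equation should change. The new exponent is predicted by the Knizhnik--Polyakov--Zamolodchikov (KPZ) formula~\cite{KPZ}. The new equation is called the \emph{string equation} of the model. In this paper we derive both for the 3-state Potts model.

\medskip
\paragraph{\bf The Potts model.}
A map is \emph{cubic} if all its vertices have degree $3$, and \emph{rooted} if one corner is distinguished. Colour the vertices with $1,2,3$, and give a weight $\nu$ to each edge whose endpoints have the same colour. We denote by $Z_{g,n}(\nu)$ the total weight of coloured rooted cubic maps of genus $g$ with $2n$ vertices.

The planar model was studied in physics through matrix integrals~\cite{Daul,EB,ZJ}. Bernardi and Bousquet-M\'elou proved that its generating function is algebraic~\cite{BeBM}. Bousquet-M\'elou and Notarantonio then computed it~\cite{BMN}. They showed that the exponent is $-5/2$, except at
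\[
\nu_c=1+\sqrt{47},
\]
where it is $-11/5$.

\medskip
\paragraph{\bf Positive genus.}
With two colours the model is a two-matrix model, and much is known. Bousquet-M\'elou, Carrance and Louf obtained a recursion for cubic maps of any genus~\cite{BMCL}. Duits, Hayford and Lee proved that the quartic matrix integral converges near its critical point to a solution of the $(3,4)$ string equation~\cite{DHL}; the estimate of the partition function in fixed genus appears there as a conjecture. For $O(n)$ loop models, singular exponents in all topologies are studied in~\cite{BE,BGF}.

With three colours, the biorthogonal polynomials used in~\cite{DHL} are no longer available. Di Francesco and Kutasov~\cite{DFK} proposed in 1990, working in the continuum, that the string equation should come from the Drinfeld--Sokolov hierarchy of type $D_4$; see~\cite{AN} for recent computations on that side. We know of no earlier derivation of a string equation from the 3-state model on maps.

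\medskip
\paragraph{\bf The string equation.}
The equation that we obtain involves a function $y(x)$ and a parameter $t$, which measures the distance to the critical temperature:
\begin{multline}\label{eq:string}
y^{(8)}-40\,yy^{(6)}-120\,y'y^{(5)}-\tfrac{650}{3}\,y''y^{(4)}-\tfrac{350}{3}\,(y''')^2+500\,y^2y^{(4)}+2000\,yy'y'''\\
+1500\,y(y'')^2+2200\,(y')^2y''-2400\,y^3y''-3600\,y^2(y')^2+720\,y^5\\
+t\left(8y^{(4)}-60\,yy''-30\,(y')^2\right)-9t^2y=720\,x .
\end{multline}
It has a unique formal solution
\[
y=\sum_{g,k\ge0}y_{g,k}\,t^kx^{(1-11g-2k)/5}\qquad\text{with } y_{0,0}=1 .
\]
For instance, $y_{1,0}=-1/15$ and $y_{2,0}=-748/5625$. Let
\[
\Theta_g(t)=-\sum_{k\ge0}\frac{y_{g,k}\,t^k}{\Gamma\big((11g+2k-1)/5\big)} .
\]
We parametrize a neighbourhood of $\nu_c$ by $\nu(t)=1+\sqrt{2+5(3+t/4)^2}$, and set
\[
w(t)=\frac12\Big(4+\frac t4\Big)^3-\frac32\Big(4+\frac t4\Big)+\frac14,\qquad
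\mu(t)=\frac{(\nu(t)+2)^3(\nu(t)-1)^3}{w(t)} .
\]
Here is our main result.

\begin{Theorem}\label{thm:main}
Let $g\ge0$. The function $\Theta_g$ is entire, and $\Theta_g(0)>0$. With $t_n=t\,(35/(2n))^{2/5}$, we have
\[
\lim_{n\to\infty}\frac{Z_{g,n}(\nu(t_n))}{\mu(t_n)^n\,n^{11(g-1)/5}}=6\left(\frac{35}2\right)^{(1-g)/5}\Theta_g(t),
\]
uniformly for $t$ in compact subsets of $\mathbb C$. In particular,
\[
Z_{g,n}(\nu_c)\sim 6\,\Theta_g(0)\left(\frac{35}2\right)^{(1-g)/5}n^{11(g-1)/5}\left(\frac{4\,(47+3\sqrt{47})^3}{105}\right)^{n}.
\]
\end{Theorem}

The exponent $11(g-1)/5$ is the KPZ prediction for central charge $4/5$.

\medskip
\paragraph{\bf Other values of $\boldsymbol\nu$.}
Let $a=\sum_g a_gx^{(1-5g)/2}$, with $a_0=1$, be the formal solution of the Painlev\'e equation $a^2-a''/6=x$. Let $c_g=-a_g/\Gamma((5g-1)/2)$. Then $c_1=1/48$, and the recursion for $a_g$ shows that every $c_g$ is positive. We leave aside the classical case $\nu=1$ of uncoloured maps.

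\begin{Theorem}\label{thm:off}
Let $\nu\ge0$, with $\nu\notin\{1,\nu_c\}$. Set $\kappa=1$ if $\nu<\nu_c$, and $\kappa=3$ if $\nu>\nu_c$. There exist $\mu_\nu,\gamma_\nu>0$ such that, for every $g\ge0$,
\[
Z_{g,n}(\nu)\sim 6\,c_g\,\kappa^g\,\gamma_\nu^{(1-g)/2}\,n^{5(g-1)/2}\,\mu_\nu^{\,n}.
\]
\end{Theorem}

On the torus, the partition function is thus equivalent to a pure exponential times $1/8$, $2/5$ or $3/8$, according to whether $\nu<\nu_c$, $\nu=\nu_c$ or $\nu>\nu_c$.

\medskip
\paragraph{\bf Zeros.}
Since Theorem~\ref{thm:main} holds for complex $t$, it locates the zeros of the partition function near the critical point.

\begin{Corollary}\label{cor:zeros}
For each $g\ge0$, the distance from $\nu_c$ to the nearest complex zero of the polynomial $Z_{g,n}$, multiplied by $n^{2/5}$, has a finite positive limit.
\end{Corollary}

\medskip
\noindent{\bf Outline of the paper.}
Section~\ref{sec:prelim} introduces our series and recalls the one result of~\cite{BMN} that we use. In Section~\ref{sec:func} we establish two difference equations that hold in all genera. In Section~\ref{sec:planar} we study their planar part, a cubic curve. In Section~\ref{sec:string} we expand them near the dominant singularity, in the spirit of the double scaling computations of~\cite{DGZ}, and obtain~\eqref{eq:string}. The three statements above are proved in Section~\ref{sec:asympt}.

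\section{Preliminaries}\label{sec:prelim}

\subsection{Generating functions}
Let $\lambda=(\nu+2)(\nu-1)$. In addition to the Potts weight, we give a weight $w$ to each face and $1/\lambda$ to each edge. A cubic map of genus $g$ with $2n$ vertices has $3n$ edges and $n+2-2g$ faces. We set
\[
F=\sum_{g\ge0}\hbar^{2g-2}F_g(w),\qquad F_g(w)=\sum_{n\ge1}\frac{Z_{g,n}(\nu)}{6n}\,\frac{w^{n+2-2g}}{\lambda^{3n}} .
\]
We also need maps that are cubic except for one or two \emph{leaves} (vertices of degree $1$).
\begin{itemize}
\item In $L=\sum_g\hbar^{2g-1}L_g(w)$, the series $L_g$ counts coloured maps of genus $g$ with one leaf, coloured $1$.
\item In $\chi=\sum_g\hbar^{2g}\chi_g(w)$, the series $\chi_g$ counts coloured maps of genus $g$ with two ordered leaves, with a sign $+$ if they are coloured $(1,1)$ and a sign $-$ if they are coloured $(1,2)$. Other colourings of the leaves are not counted.
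\end{itemize}
Write the Potts weight of each edge as $1+(\nu-1)\mathbf 1_{\rm monochromatic}$, and expand the product. The signed sum over the colourings of a map with two leaves becomes $\sum_E(\nu-1)^{|E|}3^{c(E)-1}$. Here $E$ runs over the sets of edges that connect the two leaves, and $c(E)$ is the number of components of the spanning subgraph $E$. Hence
\begin{equation}\label{eq:FK}
\chi_g\text{ has non-negative coefficients when }\nu>1 .
\end{equation}

\subsection{The planar case}
Let $K_i(z)$ count by faces the coloured rooted planar maps in which the root vertex has degree $i$ and colour $1$, and all other vertices have degree $3$. Then
\begin{equation}\label{eq:K}
L_0(w)=\lambda^4K_1(w/\lambda^3),\qquad 3K_3(z)=\sum_nZ_{0,n}(\nu)z^{n+2}.
\end{equation}

\begin{Proposition}[{\cite[Cor.~5 and Prop.~16]{BMN}}]\label{prop:BMN}
For every $\nu\ge0$, the series $K_1$ and $K_3$ are algebraic and have the same radius of convergence. This radius is their only singularity on the circle of convergence.
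\end{Proposition}

\section{Functional equations}\label{sec:func}

For a series $G(w)$, we write $G^\pm(w)=G(w\pm\hbar)$ and $\sigma G(w)=G(w+\hbar/2)+G(w-\hbar/2)$. Our unknowns are the following two elements of $\mathbb Q(\nu)[[w,\hbar^2]]$:
\begin{equation}\label{eq:Ru}
R=\frac{w\,\exp(F^+-2F+F^-)}{(\nu+2)^2(\nu-1)},\qquad u=\frac{\nu+2}2-L\Big(w+\frac\hbar2\Big)+L\Big(w-\frac\hbar2\Big).
\end{equation}
We use the abbreviations
\[
p=\sigma u,\qquad P=Rp,\qquad S=R(w+\hbar/2)R(w-\hbar/2),\qquad Y=R\,(p^2+P^++P^-).
\]

\begin{Proposition}\label{prop:system}
We have $\chi=Y-3P$, and
\begin{align}
\sigma(Y-2P)+u^2-3u-2S&=(\nu+2)(\nu-4)/4,\label{eq:E1}\\
Rp^2(p-3)+3P(P^++P^-)+2\,\sigma\big(S(S^++S^--S-3u)\big)&=w.\label{eq:E2}
\end{align}
\end{Proposition}

All coefficients are rational in $\nu$, so it suffices to prove this for $\nu<-2$. For such values the matrix integral of the model converges absolutely.

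\subsection{A matrix integral}
Let $m=(\nu+2)/2<0$, let $\hbar>0$, and let $b_0,\dots,b_3$ be real. Define
\[
I_N=\int\exp\Big(\frac1\hbar\Tr\Big[b_0X-\frac{X^2}2+\sum_{i=1}^3\Big((X+b_i)M_i-\frac{M_i^3}3\Big)\Big]\Big)\,dX\,dH_1\,dH_2\,dH_3,
\]
where $X$ and the $H_i$ are Hermitian $N\times N$ matrices and $M_i=m+\mathrm iH_i$. The modulus of the integrand is Gaussian. We write $\partial_i=\hbar\,\partial/\partial b_i$, and call \emph{base point} the point $b_0=0$, $b_1=b_2=b_3=m^2-3m=(\nu+2)(\nu-4)/4$.

At the base point, integrating over $X$ leaves a Gaussian integral times the expectation of $\exp(\mathrm i\sum_i\Tr H_i^3/(3\hbar))$, a function of modulus $1$. The propagator between $\mathrm iH_i$ and $\mathrm iH_j$ is $\hbar\nu/\lambda$ if $i=j$, and $\hbar/\lambda$ otherwise. Taylor's and Wick's formulas then give the usual expansions in maps~\cite{BIZ}, as $\hbar\to0$ with $N$ fixed. The logarithm of the expectation has expansion $F(N\hbar)$, and
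\begin{equation}\label{eq:wick}
\partial_1\log I_N\sim Nm-L(N\hbar),\qquad(\partial_1^2-\partial_1\partial_2)\log I_N\sim\chi(N\hbar).
\end{equation}

Let $\varphi(x)=\int_{\mathbb R}\exp\big((xs-s^3/3)/\hbar\big)\,dh$, where $s=m+\mathrm ih$, and let $\varphi_i^{[j]}(x)=(\hbar\, d/dx)^j\varphi(x+b_i)$. We write $\varphi_i$ for $\varphi_i^{[0]}$. The Airy equation $\hbar^2\varphi''=x\varphi$ gives
\begin{equation}\label{eq:airy}
\varphi_i^{[j+2]}=(x+b_i)\varphi_i^{[j]}+j\hbar\,\varphi_i^{[j-1]}.
\end{equation}
Let $D_i=\det(\varphi_i^{[j]}(x_k))_{0\le j<N,\,1\le k\le N}$, let $V=\prod_{k<l}(x_l-x_k)$, and let $d\mu(x)=e^{(b_0x-x^2/2)/\hbar}dx$. The Harish-Chandra--Itzykson--Zuber formula~\cite{IZ} gives
\[
I_N=\frac{(-\pi^4\hbar^3)^{N(N-1)/2}}{\prod_{j<N}j!}\,\tau_N,\qquad
\tau_N=\frac1{N!}\int\frac{D_1D_2D_3}{V}\prod_{k=1}^Nd\mu(x_k).
\]
The quadratic form in the $H_i$ has determinant $(\nu+2)^2(1-\nu)$. Evaluating the Gaussian factor, we find at the base point
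\begin{equation}\label{eq:ratio}
\tau_{N+1}\tau_{N-1}/\tau_N^2\sim R(N\hbar).
\end{equation}

\subsection{Two bilinear identities}
In the rest of this section, the superscripts $\pm$ shift $N$ by $\pm1$, and $\{i,j,k\}=\{1,2,3\}$ in statements. Let $f=\log\tau_N$, with indices denoting the derivatives $\partial_i$. It is well defined near the base point for $\hbar$ small. We define the sequences
\[
R=\frac{\tau^+\tau^-}{\tau^2},\quad S=RR^+,\quad u_i=f_i^+-f_i,\quad v=f_0^+-f_0,\quad p_i=u_i+u_i^-,\quad P_i=Rp_i .
\]
By convention, $\tau_0=1$, $R=0$ for $N\le0$, and $u_i=v=0$ for $N<0$.

\begin{Lemma}\label{lem:hirota}
For $N\ge0$,
\begin{equation}\label{eq:H}
f_{ij}=P_k,\qquad f_{ii}+f_{ii}^++u_i^2-v-b_i=2S .
\end{equation}
\end{Lemma}

These equations are of known types: a Toda lattice of BKP type~\cite{HIT}, and the first equation of the charged BKP hierarchy~\cite{KvdL}. We guessed them from the Gromov--Witten theory of the sphere with three orbifold points of order $2$~\cite{MST,CM}, but the proof does not use this link.

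\begin{proof}
The case $N=0$ follows from~\eqref{eq:airy}, so let $N\ge1$. For even $N$, Okada's identity (\cite{Okada}; see also~\cite{IOTZ}) states that
\[
\Pf\left(\frac{(z_l-z_k)(z'_l-z'_k)}{x_l-x_k}\right)_{k,l\le N}=\frac{\det\big(x_k^j,\ z_kx_k^j\big)\,\det\big(x_k^j,\ z'_kx_k^j\big)}{V},
\]
where $0\le j<N/2$ in both determinants. By~\eqref{eq:airy}, the rows of $D_i$ may be replaced by $\varphi_i,\varphi_i^{[1]},x\varphi_i,x\varphi_i^{[1]},\dots$ Hence $D_2D_3/V$ is the Pfaffian with entries $(W_2W_3)(x_k,x_l)/(x_l-x_k)$, where
\[
W_i(x,x')=\varphi_i(x)\varphi_i^{[1]}(x')-\varphi_i^{[1]}(x)\varphi_i(x').
\]
For odd $N$, the same holds with an additional first row $\varphi_2\varphi_3(x_k)$. To see this, take the identity of size $N+1$, extract the coefficient of $z_{N+1}z'_{N+1}$, and let $x_{N+1}\to\infty$.

Denote by $(\cdots)$ the Pfaffians built on the integers and on three letters $\sfa,\sfb,\sfc$, with entries
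\begin{gather*}
(j,k)=\iint\varphi_1^{[j]}(x)\varphi_1^{[k]}(x')\frac{(W_2W_3)(x,x')}{x'-x}\,d\mu(x)\,d\mu(x'),\\
(\sfa,j)=\int\varphi_1^{[j]}\varphi_2\varphi_3\,d\mu,\qquad(\sfb,j)=\partial_2(\sfa,j),\qquad(\sfc,j)=\partial_3(\sfa,j).
\end{gather*}
The entries between two letters are zero. For a sequence $I$ of $N$ integers, let $\tau(I)$ be obtained from $\tau_N$ by using in $D_1$ the rows $\varphi_1^{[j]}$, $j\in I$. By de Bruijn's formula~\cite{dB}, $\tau(I)=(I)$ if $N$ is even, and $\tau(I)=(\sfa,I)$ if $N$ is odd.

Since $\partial_iW_i=(x'-x)\varphi_i(x)\varphi_i(x')$, we have $\partial_2(j,k)=(\sfc,\sfa,j,k)$ and $\partial_3(j,k)=(\sfb,\sfa,j,k)$. These derivatives have rank $2$, so that
\[
\partial_2(I)=(\sfc,\sfa,I),\quad\partial_3(I)=(\sfb,\sfa,I),\quad\partial_2(\sfa,I)=(\sfb,I),\quad\partial_3(\sfa,I)=(\sfc,I).
\]
We now use two classical identities~\cite{Knuth}, in which $1,2,3,4$ stand for any four indices:
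\begin{align*}
(I)(I,1,2,3,4)&=(I,1,2)(I,3,4)-(I,1,3)(I,2,4)+(I,1,4)(I,2,3)&&(|I|\text{ even}),\\
(I,1)(I,2,3,4)&=(I,2)(I,1,3,4)-(I,3)(I,1,2,4)+(I,4)(I,1,2,3)&&(|I|\text{ odd}).
\end{align*}
Take $I=(0,\dots,N-2)$ and $(i,j,k)=(N-1,N,N+1)$. The indices $\sfa,\sfb,i,j$ (for $|I|$ even) or $\sfa,\sfc,i,j$ (for $|I|$ odd) give
\[
\tau(I,i)\,\partial_2\tau(I,j)-\tau(I,j)\,\partial_2\tau(I,i)=\tau(I)\,\partial_3\tau(I,i,j)-\tau(I,i,j)\,\partial_3\tau(I).
\]
As $\tau(I,i)=\tau_N$ and $\tau(I,j)=\partial_1\tau_N$, this is $f_{12}=P_3$. For both parities, the indices $\sfa,i,j,k$ give
\[
\tau_{N-1}\tau_{N+2}=\tau_N\,\tau(I,j,k)-\partial_1\tau_N\,\partial_1\tau_{N+1}+\tau_{N+1}\,\tau(I,k).
\]
The operator $\partial_0+Nb_1$ multiplies $D_1$ by $\sum_l(x_l+b_1)$. By~\eqref{eq:airy}, this amounts to raising the index of one row by $2$, in all possible ways. Therefore
\[
2\tau(I,k)=(\partial_1^2+\partial_0+Nb_1)\tau_N,\qquad2\tau(I,j,k)=(\partial_1^2-\partial_0-(N+1)b_1)\tau_{N+1}.
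\]
This proves the second identity for colour $1$. The other cases follow by permuting the colours.
\end{proof}

\subsection{Closing the system}
Let $T=S(S^++S^--S)$, and
\begin{align*}
Y_i&=R\,(p_jp_k+P_i^++P_i^-),\\
\Xi&=Rp_1p_2p_3+\textstyle\sum_iP_i(P_i^++P_i^-)+R\,\partial_0(R^+-R^-)+2(T+T^-).
\end{align*}

\begin{Lemma}\label{lem:close}
Consider any sequence $\tau_N$ satisfying~\eqref{eq:H}, possibly with the term $b_i$ replaced by a constant. Then $f_{0i}-Y_i$ is independent of $N$. If this difference vanishes identically for all $i$, then $f_{00}-\Xi$ is independent of $N$.
\end{Lemma}

\begin{proof}
Write $\nabla G=G^+-G$. We have $\partial_iR=(u_i-u_i^-)R$ and $\partial_0R=(v-v^-)R$. Then~\eqref{eq:H} gives
\[
\partial_1P_3=(u_1-u_1^-)P_3+R(P_2^+-P_2^-),\qquad\partial_1P_1=\partial_0R+2R(S-S^-).
\]
For the second formula, subtract the second equation of~\eqref{eq:H} at $N-1$ from the same equation at $N$.

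Apply $\partial_2$ to that equation, with $i=1$. Since $\partial_2S=RP_2^+-R^+P_2$, we obtain
\[
\nabla f_{02}=2u_1\nabla P_3+\partial_1(P_3+P_3^+)-2\partial_2S=\nabla\big(p_1P_3+R(P_2^++P_2^-)\big)=\nabla Y_2 .
\]
Applying $\partial_0$ instead, and using $f_{01}=Y_1$, we obtain
\[
\nabla f_{00}=2u_1\nabla Y_1+\partial_1(Y_1+Y_1^+)-2\partial_0S,
\]
where
\begin{multline*}
\partial_1Y_1=(u_1-u_1^-)Y_1+P_2(P_2^+-P_2^-)+P_3(P_3^+-P_3^-)\\+R\,\partial_0(R^++R^-)+2S(S^+-S)+2S^-(S^--S^{--}).
\end{multline*}
We now group the terms of $\nabla f_{00}$. Those containing $Y_1$ add up to $\nabla(p_1Y_1)$. Those containing $P_i$, for $i=2,3$, add up to $\nabla(P_i(P_i^++P_i^-))$. Those containing $\partial_0$ give $\nabla(R\,\partial_0(R^+-R^-))$, and the remaining ones give $2\nabla(T+T^-)$. The total is $\nabla\Xi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:system}]
For the matrix integral, $f_{0i}$, $Y_i$, $f_{00}$ and $\Xi$ all vanish at $N=0$. Hence $f_{0i}=Y_i$ and $f_{00}=\Xi$. The integral $\tau_N$ is unchanged by a common translation of the $x_k$, which gives $f_0=f_1+f_2+f_3+Nb_0$. Differentiate this relation and specialize to the base point, where the colour indices can be dropped:
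\begin{equation}\label{eq:three}
v=3u,\qquad f_{11}=Y-2P,\qquad\Xi-3Y=N\hbar .
\end{equation}
The first two relations turn the second equation of~\eqref{eq:H} into~\eqref{eq:E1}, at $w=(N+1/2)\hbar$. Moreover, $v=3u$ implies
\[
R\,\partial_0(R^+-R^-)-3R(P^++P^-)=-6(uS+u^-S^-),
\]
so the third relation is~\eqref{eq:E2} at $w=N\hbar$. Finally, $f_{11}-f_{12}=Y-3P$.

By~\eqref{eq:wick} and~\eqref{eq:ratio}, the three identities thus hold for the formal series, at all large integers $N$. Each homogeneous component in $(w,\hbar)$ is a polynomial in $N$, so they hold identically.
\end{proof}

\section{The planar curve}\label{sec:planar}

\subsection{A cubic and its Jacobian}
Write $R=\sum_g\hbar^{2g}R_g(w)$, and similarly for $u$ and $p$. At $\hbar=0$, Proposition~\ref{prop:system} says that $(p_0,R_0)$ solves
\begin{equation}\label{eq:AB}
\begin{aligned}
A(p,R)&:=(p-3)^2+8Rp(p-2)+8R^2(2p-1)=(\nu-1)^2,\\
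B(p,R)&:=Rp^2(p-3)+6R^2p(p-1)+4R^4=w,
\end{aligned}
\end{equation}
with $(p_0,R_0)=(\nu+2,0)$ at $w=0$.

\begin{Remark}
For generic $\nu$, the first equation defines a smooth cubic, on which $B$ has three poles, of orders $3$, $4$ and $4$. This accounts for the genus $1$ and the degree $11$ found in~\cite{BMN}.
\end{Remark}

Let us linearize the left-hand sides of~\eqref{eq:E1} and~\eqref{eq:E2} around \emph{constant} values of $p=2u$ and $R$. Let $s=\sigma^2$, so that $G^++G^-=(s-2)G$. We find, respectively,
\begin{equation}\label{eq:lin}
G_1\,\delta u+RG_2\,\sigma\,\delta\log R\qquad\text{and}\qquad3RG_2\,\sigma\,\delta u+RG_3\,\delta\log R,
\end{equation}
where
\begin{gather*}
G_1=p-3+2sR(p-1)+s(s-2)R^2,\qquad G_2=p(p-2)+R(sp-2),\\
G_3=p^2(p-3)+3sRp(p-1)+2s(s-2)R^3 .
\end{gather*}
The determinant of this system factors. Comparing the coefficients of $R^0,\dots,R^5$, one checks that $G_1G_3-3sRG_2^2=\Delta_1(s)\Delta_2(s)$, with
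\begin{align*}
\Delta_1(s)&=p-sR(p-1)+s(s-2)R^2,\\
\Delta_2(s)&=p(p-3)^2-3sRp+6sR^2(p-1)+2s(s-2)R^3 .
\end{align*}
We write $\Delta_i$ for $\Delta_i(4)$. At $s=4$ we have $(A_p,A_R,B_p,B_R)=(2G_1,8G_2,3RG_2,G_3)$. Hence the Jacobian of~\eqref{eq:AB} is
\[
J=A_pB_R-A_RB_p=2\Delta_1\Delta_2 .
\]

Where $A_p\ne0$, let $\cD=R(\partial_R-(A_R/A_p)\partial_p)$ be the derivative with respect to $\log R$ along the cubic. We have
\[
\partial_s\Delta_1(4)=R(6R+1-p),\qquad\partial_s\Delta_2(4)=-3R(1-2R)(p+2R),
\]
and another expansion gives
\begin{equation}\label{eq:D}
\cD\Delta_1=4\,\partial_s\Delta_1(4)-\frac{8R(p+2R-2)}{A_p}\Delta_1,\qquad
\cD\Delta_2=12\,\partial_s\Delta_2(4)-\frac{24R(p+4R)}{A_p}\Delta_2 .
\end{equation}

The critical point will be $(p,R)=(4,1/2)$, where $A=47$ and $B=105/4$. More generally, the cubic with $\nu=\nu(t)$ passes through $(4+t/4,1/2)$, where $B=w(t)$. Put $R=e^\rho/2$, and give \emph{weight} $2$ to $\rho$ and to $s-4$, and weight $4$ to $t$. Let $O_k$ denote terms of weight at least $k$. On this cubic we have $p=4+t/4-2\rho+O_6$, and even $p=4-2\rho+O(\rho^4)$ if $t=0$. Consequently,
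\begin{equation}\label{eq:crit}
\begin{aligned}
4\Delta_1(s)&=(s-4)^2+10\rho(s-4)+20\rho^2-t+O_6,\\
4\Delta_2(s)&=(s-4)^2+30\rho(s-4)+180\rho^2+9t+O_6 .
\end{aligned}
\end{equation}

\subsection{The dominant singularity}
From now on, $\nu\ge0$ and $\nu\ne1$, unless $\nu=\nu(t)$.

\begin{Lemma}[\bf The radius of convergence]\label{lem:radius}
The series $F_0$ has radius $|w_*|$, where $w_*/\lambda^3>0$. As $w$ goes from $0$ to $w_*$, the pair $(p_0,R_0)$ tends to a point $(p_*,R_*)$ with $R_*>0$ and $A_p\ne0$. If $\nu>1$, then $p_*\ge3$. Moreover, at this point,
\begin{itemize}
\item if $\nu>\nu_c$, then $\Delta_1=0$, $\Delta_2\neq0$ and $\partial_s\Delta_1(4)\ne0$;
\item if $\nu<\nu_c$, then $\Delta_2=0$, $\Delta_1\neq0$ and $\partial_s\Delta_2(4)\ne0$;
\item if $\nu=\nu_c$, then $(p_*,R_*)=(4,1/2)$ and $w_*=105/4$.
\end{itemize}
\end{Lemma}

\begin{proof}
Both $\Delta_1$ and $\Delta_2$ are positive at $(\nu+2,0)$. On the line $R=1/2$, we have
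\[
A=5(p-1)^2+2,\qquad\Delta_1=4-p,\qquad\Delta_2=(p-1)^2(p-4).
\]
On the segment $p=3$, $0<R\le1/2$, we have $A\le22$, $\Delta_1=3-8R+8R^2>0$ and $\Delta_2=4R(4R^2+12R-9)<0$.

$\bullet$ Let $\nu>1$. In the region $p\ge3$, $0<R\le1/2$, both $A_p$ and $A_R$ are positive. So the cubic crosses this region along an arc on which $R$ increases. The arc starts at $(\nu+2,0)$ and ends on one of the two sides above.

A zero of $\Delta_1$ with $R<1/2$ must have $R>1/4$. Then $\Delta_1$ decreases with $p$, and it equals $(1-2R)(1+8R)>0$ at $p=6R+1$. Hence $p>6R+1$ at such a zero. By~\eqref{eq:D}, $\cD\Delta_i<0$ at every zero of $\Delta_i$ on the arc with $R<1/2$, for $i=1,2$. Thus each $\Delta_i$ has at most one such zero, and stays negative after it as long as $R<1/2$.

If $\nu>\nu_c$, then $\Delta_1<0<\Delta_2$ at the end of the arc, so only $\Delta_1$ vanishes. If $\nu<\nu_c$, the signs are reversed and only $\Delta_2$ vanishes. If $\nu=\nu_c$, the arc ends at $(4,1/2)$. By~\eqref{eq:crit}, both factors are positive just before this point, so neither vanishes earlier.

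$\bullet$ Let $0\le\nu<1$. In the region $2\le p\le3$, $R>0$, we have $A_R>0$. So the cubic is a graph over $p\in[\nu+2,3]$, and $24R^2\le A\le1$ on it. Hence $R<1/4$ and $\Delta_1>0$, while $\Delta_2$ changes sign. At a zero of $\Delta_2$ we have $A_pB_R=\frac38RA_R^2\ne0$, so that $A_p\ne0$.

In both cases, let $(p_*,R_*)$ be the first zero of $J$ on the arc, and let $w_*=B(p_*,R_*)$. Before this point, $w$ is a local coordinate on the arc, and has the sign of $\lambda$. At this point, $R$ is a local coordinate and $dw/dR=J/A_p=0$. Hence $R_0$ is analytic on the segment $[0,w_*)$ and singular at $w_*$. By~\eqref{eq:Ru}, the same holds for $F_0$. We conclude with Pringsheim's theorem, since $F_0(\lambda^3z)/\lambda^6$ has non-negative coefficients.
\end{proof}

An \emph{indented disc} is a set $\{|\zeta|\le1+\delta,\ \zeta\ne1,\ |\arg(\zeta-1)|\ge\phi\}$, with $\delta>0$ and $0<\phi<\pi/2$.

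\begin{Lemma}[\bf Analytic continuation]\label{lem:cont}
There is an indented disc in the variable $\zeta=w/w_*$ on which $J(p_0,R_0)\ne0$ and all the series $p_g$, $R_g$, $F_g''$ and $\chi_g$ are analytic.
\end{Lemma}

\begin{proof}
By~\eqref{eq:K}, \eqref{eq:Ru} and Proposition~\ref{prop:BMN}, the series $p_0$ and $R_0$ are analytic on an indented disc. Suppose that $J=0$ at a point $w\ne w_*$ with $|w|\le|w_*|$. By~\eqref{eq:AB}, the vector $(p_0',R_0')$ is annihilated by $dA$ but not by $dB$. As these two forms are linearly dependent, $A_p=A_R=0$. Eliminating $R$ gives
\[
(p-1)\big(2(p-1)^3+1\big)=0 .
\]
If $\nu>1$, this is impossible: the series $\nu+2-p_0=2L_0'$ has non-negative coefficients, so $\Re\, p_0\ge p_*\ge3$. Now let $\nu<1$. At the singular points, $A$ equals either $2$, or $3e^2-3e+4$ with $e^3=-1/2$. The latter value is non-real or larger than $4$, while $(\nu-1)^2\le1$. Hence $J\ne0$ on the closed disc minus $w_*$. Since $J(p_0,R_0)$ is algebraic, it has no zero on a smaller indented disc.

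For $g\ge1$, the coefficients of $\hbar^{2g}$ in~\eqref{eq:E1} and~\eqref{eq:E2} form a linear system for $(u_g,R_g)$, whose determinant is a non-zero constant times $J$. Its other terms are polynomials in the $u_h$ and $R_h$, for $h<g$, and in their derivatives. By induction, $u_g$ and $R_g$ are analytic, and so are $p_g$ and $\chi_g$. Finally, with $\partial=\hbar\,d/dw$, Equation~\eqref{eq:Ru} reads
\begin{equation}\label{eq:F2}
\sum_g\hbar^{2g}F_g''=\left(\frac{\partial}{2\sinh(\partial/2)}\right)^2\log\frac{(\nu+2)^2(\nu-1)R}{w},
\end{equation}
and $R_0/w$ does not vanish, because $R$ divides $B$.
\end{proof}

\section{Derivation of the string equation}\label{sec:string}

\subsection{Reduction to a single equation}
We work near $(p_*,R_*)$, and set $\rho=\log(R/R_*)$. If $\nu=\nu(t)$, we take $R_*=1/2$ and treat $t$ as a small parameter. In this section, primes denote $\partial=\hbar\,d/dw$, so that $\sigma=2\cosh(\partial/2)$ and $s=4+\partial^2+O(\partial^4)$. We give weight $1$ to $\partial$, hence weight $j+2$ to $\rho^{(j)}$.

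Since $A_p\ne0$, Equation~\eqref{eq:E1} can be solved for $u$, uniquely and order by order in $\hbar$. The solution $u[\rho]$ is a formal series in $\rho',\rho'',\dots$ with coefficients analytic in $\rho$ and $t$. Each of its terms has an even number of derivatives. Substituting it in~\eqref{eq:E2} gives one equation,
\[
\cE[\rho]=w .
\]
This equation has two useful properties.

First, by~\eqref{eq:lin}, the linearization of $\cE$ at a constant $\rho$ is the operator
\begin{equation}\label{eq:Phi}
\Phi=R\,\Delta_1(s)\Delta_2(s)/G_1,
\end{equation}
where $(p,R)$ is the corresponding point of the cubic.

Second, $\cE$ is a variational derivative. Indeed, consider the density
\begin{multline*}
\cL=Rp^2(p-3)+3P(w+\tfrac\hbar2)P(w-\tfrac\hbar2)+2S(w+\tfrac\hbar2)S(w-\tfrac\hbar2)-S^2-6uS\\
+u^3-\tfrac92u^2-\tfrac34(\nu+2)(\nu-4)u .
\end{multline*}
The operator $\sigma$ is formally self-adjoint, and $S=\exp(\sigma\log R)$. Hence $\delta\cL/\delta u$ is three times the difference of the two sides of~\eqref{eq:E1}, and $\delta\cL/\delta\rho$ is the left-hand side of~\eqref{eq:E2}. By the chain rule, $\cE$ is the variational derivative of $\cL[\rho,u[\rho]]$.

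\begin{Lemma}[\bf The case $\boldsymbol{\nu\ne\nu_c}$]\label{lem:PI}
With $\kappa$ as in Theorem~\ref{thm:off}, there exists $\eta\ne0$ such that
\[
\cE[\rho]=w_*+\eta\left(\rho^2+\tfrac\kappa6\rho''\right)+O_6 .
\]
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:radius} and~\eqref{eq:D}, we have $\Phi=2\eta\,(\rho+\frac\kappa{12}\partial^2)+O_4$ for some $\eta\neq0$. The only monomials of weight at most $4$ in $\cE-w_*$ are $\rho$, $\rho^2$ and $\rho''$, and their coefficients can be read off from $\Phi$.
\end{proof}

\subsection{Exact solutions at the critical point}
At $\nu_c$, the operator $\Phi$ does not determine all the terms that we need. The missing ones will be fixed by explicit solutions.

\begin{Lemma}\label{lem:exact}
Let $t=0$. For $G=\cE-105/4$ and for $G=Y-3P-4$, both expressed in terms of $\rho$, the part of lowest weight of $G$ vanishes at $\rho=(\log\psi)''$, for every non-zero polynomial $\psi$ of degree at most $2$.
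\end{Lemma}

\begin{proof}
Take $\hbar=1$ and $\tau_N=e^Q\,\psi(N-b_1-b_2-b_3-3b_0)$. Here $Q$ is the quadratic form in $N,b_0,\dots,b_3$ with second derivatives
\begin{gather*}
Q_{NN}=-\log2,\qquad Q_{Ni}=2,\qquad Q_{N0}=6,\\
Q_{ij}=2,\qquad Q_{ii}=6,\qquad Q_{0i}=10,\qquad Q_{00}=225/4,
\end{gather*}
for distinct $i,j\in\{1,2,3\}$. Let $D^k\psi\cdot\psi$ denote the $k$th derivative of $\psi(x+z)\psi(x-z)$ at $z=0$. With the term $b_i$ replaced by $19/2=(\nu_c+2)(\nu_c-4)/4$, the two equations~\eqref{eq:H} read
\begin{gather*}
\big(2\cosh D-\tfrac D2\sinh D-2-\tfrac{D^2}2\big)\,\psi\cdot\psi=0,\\
\big((D^2+\tfrac12)\cosh\tfrac D2-D\sinh\tfrac D2-\tfrac12\cosh\tfrac{3D}2\big)\,\psi\cdot\psi=0 .
\end{gather*}
Both symbols are $O(D^6)$, and $D^k\psi\cdot\psi=0$ for $k>4$. So both equations hold.

As $N\to\infty$, we have $(p,R)\to(4,1/2)$, hence $Y\to10$ and $\Xi\to225/4$. By Lemma~\ref{lem:close}, $Y=f_{0i}$ and $\Xi=f_{00}$. Writing $U=(\log\psi)''$, we thus have
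\[
v=3u,\qquad P=2+U,\qquad f_{11}=6+U,\qquad Y=10+3U,\qquad\Xi=225/4+9U .
\]
Therefore $Y-3P=4$, and~\eqref{eq:three} holds with $105/4$ in place of $N\hbar$. So~\eqref{eq:E1} holds, and the left-hand side of~\eqref{eq:E2} equals $105/4$.

Now replace $\psi(x)$ by $\psi(\varepsilon x)$, and expand in $\varepsilon$ with $\varepsilon x$ fixed. Then $\rho=\varepsilon^2U+O(\varepsilon^4)$ and $u=2+O(\varepsilon^2)$, and each derivative brings a factor $\varepsilon$. By uniqueness, $u=u[\rho]$. Hence $G[\rho]=0$, and the lowest order in $\varepsilon$ gives the lemma.
\end{proof}

\subsection{The critical expansion}

\begin{Proposition}\label{prop:ode}
Let $\nu=\nu(t)$. Then $480\,(w(t)-\cE[\rho])$ is, up to $O_{12}$, the left-hand side of~\eqref{eq:string} evaluated at $y=-\rho$. Moreover, for $t=0$,
\begin{equation}\label{eq:chi}
Y-3P=4+\tfrac1{120}\left(\rho^{(4)}+30\rho\rho''+60\rho^3\right)+O_8 .
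\end{equation}
\end{Proposition}

\begin{proof}
At the critical point, $R/G_1=1/30$. By~\eqref{eq:crit} and~\eqref{eq:Phi},
\begin{align*}
480\,\Phi&=(\partial^4+10\rho\partial^2+20\rho^2-t)(\partial^4+30\rho\partial^2+180\rho^2+9t)+O_{10}\\
&=\partial^8+40\rho\partial^6+500\rho^2\partial^4+2400\rho^3\partial^2+3600\rho^4+t(8\partial^4+60\rho\partial^2)-9t^2+O_{10},
\end{align*}
where $\rho$ is constant.

Modulo total derivatives, $\cL[\rho,u[\rho]]$ is a combination of monomials in which the highest derivative of $\rho$, if there is one, occurs at least twice. Those of weight at most $12$ with an even number of derivatives are the $t^k\rho^l$, the $t^k\rho^l(\rho^{(j)})^2$, and two others, namely $(\rho'')^3$ and $(\rho')^4$.

A density $C(\rho)$ contributes $d^2C/d\rho^2$ to $\Phi$, and a density $C(\rho)(\rho^{(j)})^2$ contributes $2(-1)^jC(\rho)\partial^{2j}$. The two other monomials contribute nothing. Also, $\cE[0]=w(t)$. Hence $960\,(\cE-w(t))$ is, up to $O_{12}$, the variational derivative of
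\begin{multline*}
(\rho^{(4)})^2-40\rho(\rho''')^2+500\rho^2(\rho'')^2-2400\rho^3(\rho')^2+240\rho^6\\
+t\left(8(\rho'')^2-60\rho(\rho')^2\right)-9t^2\rho^2+\alpha(\rho'')^3+\beta(\rho')^4,
\end{multline*}
for some constants $\alpha$ and $\beta$. At $t=0$ and $\rho=-k/x^2$, half of this variational derivative equals
\[
-\frac{720\,k}{x^{10}}\left(k^4-40k^3+\Big(325-\frac\beta5\Big)k^2-\Big(656+\frac{27\alpha}5\Big)k+504\right).
\]
By Lemma~\ref{lem:exact} with $\psi=x$ and $\psi=x^2$, it vanishes for $k=1$ and $k=2$. Thus $\beta+27\alpha=670$ and $4\beta+54\alpha=940$, that is,
\[
\alpha=290/9,\qquad\beta=-200 .
\]
Expanding the variational derivative with these values gives the first statement.

Now consider $Y-3P-4$ at $t=0$. For constant $\rho$, it equals $Rp(p+2R-3)-4=\rho^3/2+O(\rho^4)$. A non-zero part of weight $2$ or $4$ would be a multiple of $\rho''$, and would not vanish at $-1/x^2$. So the part of lowest weight has the form
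\[
e_1\rho^{(4)}+e_2\rho\rho''+e_3(\rho')^2+\rho^3/2 .
\]
Lemma~\ref{lem:exact} with $\psi=x$ and $\psi=x^2$ gives $e_1=1/120$ and $6e_2+4e_3=3/2$. For $\psi=x^2-1$, we have $(\rho,\rho',\rho'',\rho^{(4)})=(-2,0,-12,-240)$ at $x=0$. This gives $e_2=1/4$, hence $e_3=0$.
\end{proof}

\section{Asymptotic results}\label{sec:asympt}

We treat two regimes together.
\begin{itemize}
\item For fixed $\nu\ne\nu_c$, let $d=2$, $t=0$ and $\gamma=-w_*/\eta$. Since $w-w_*\sim\eta\rho_0^2$ on the segment $[0,w_*)$, where $\rho_0=\log(R_0/R_*)$ is real, we have $\gamma>0$.
\item For $\nu=\nu(t)$, let $d=5$, and set $w_*=w(t)$ and $\gamma=2w(t)/3$. Thus $\gamma=35/2$ at $t=0$.
\end{itemize}
Put $x=\gamma(1-w/w_*)$. By Lemma~\ref{lem:PI} and Proposition~\ref{prop:ode}, the part of lowest weight of the equation $\cE[-y]=w$ is $y^2-\kappa y''/6=x$ if $d=2$, and is~\eqref{eq:string} if $d=5$. In these equations, each derivative stands for $(\gamma\hbar/w_*)\,d/dx$.

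\begin{Lemma}[\bf Singular expansions]\label{lem:sing}
Let $g\ge0$. There exists $c>0$ such that, for $|x|\le c$ and $|t|\le c|x|^{2/5}$, with $w/w_*$ in the indented disc,
\[
F_g''(w)=-\left(\frac\gamma{w_*}\right)^{2g}x^{(1-(2d+1)g)/d}\;U_g\big(x^{1/d},\,tx^{-2/5}\big)+H_g(w),
\]
where $H_g$ is analytic near $w_*$, uniformly in $t$, and $U_g$ is analytic near $(0,0)$. If $d=2$, then $U_g(0,0)=\kappa^ga_g$. If $d=5$, then $U_g(0,t)=\sum_ky_{g,k}t^k$.
\end{Lemma}

\begin{proof}
Write $\rho=\sum_g\hbar^{2g}\rho_g$. We first show that $\rho_g$ has the stated form, without the term $H_g$.

For $g=0$, put $\rho_0=-x^{1/d}U$ and $\tilde t=tx^{-2/5}$, and divide the equation by $x$. We obtain $U^2=1+O(x^{1/2})$ if $d=2$, and $U^5-\tilde t^{\,2}U/80=1+O(x^{1/5})$ if $d=5$. The remainders are analytic in $(x^{1/d},\tilde t,U)$. The implicit function theorem gives a solution with $U(0,0)=1$. For $t=0$ this is the correct branch, because $\rho_0<0$ on the segment $(0,w_*)$.

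For small $t\ne0$, remove a small disc around $\zeta=1$ from the indented disc of $\nu_c$. What remains is compact, and $J\ne0$ on it at $t=0$. By the implicit function theorem, $(p_0,R_0)$ is analytic on this set for small $t$, and $J$ still does not vanish. By uniqueness, it agrees with the above local solution where both are defined. The proof of Lemma~\ref{lem:cont} shows that $F_g''$ is analytic on the union of the two regions.

Now let $g\ge1$, and extract the coefficient of $\hbar^{2g}$ in $\cE[\rho]=w$. The coefficient of $\rho_g$ is $x^{(d-1)/d}$ times a non-vanishing analytic function of $(x^{1/d},\tilde t)$. Consider the other terms coming from the part of $\cE$ of weight $\omega$. By the induction hypothesis, they add up to
\begin{equation}\label{eq:count}
x^{(\omega-2(2d+1)g)/(2d)}\times\big(\text{an analytic function of }(x^{1/d},\tilde t)\big).
\end{equation}
Only finitely many products of derivatives occur at this order, and their coefficients are analytic in $(\rho,t)$, so the sum over $\omega$ converges. Since $\omega$ is even and at least $2d$, the series $\rho_g$ has the required form. At $x^{1/d}=0$, only the part of weight $2d$ survives, and this identifies the leading term.

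Finally, by~\eqref{eq:F2}, $F_g''$ is the sum of $\rho_g$, of a function analytic near $w_*$, and of a linear combination of the derivatives $d^{2j}\rho_{g-j}/dw^{2j}$, for $1\le j\le g$. Each of these derivatives has the form of $\rho_g$, with an additional factor $x^{j/d}$.
\end{proof}

The terms of~\eqref{eq:string} have both signs, and it is not clear from this equation that $y_{g,0}\neq0$. We prove it by using the spin correlation $\chi$.

\begin{Lemma}[\bf The constants do not vanish]\label{lem:pos}
For all $g\ge1$, we have $y_{g,0}<0$.
\end{Lemma}

\begin{proof}
Take $t=0$, and let
\[
\widehat\chi=y^{(4)}-30yy''+60y^3=\sum_g\widehat\chi_g\,x^{(3-11g)/5}.
\]
By~\eqref{eq:chi} and the count~\eqref{eq:count}, we have for $g\ge1$, as $x\to0^+$,
\[
\chi_g(w)=-\frac1{120}\left(\frac23\right)^{2g}x^{(3-11g)/5}\big(\widehat\chi_g+o(1)\big).
\]
By~\eqref{eq:FK} and Lemma~\ref{lem:cont}, $\chi_g\ge0$ on $(0,w_*)$. Hence $\widehat\chi_g\le0$ for $g\ge1$.

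Let $\theta_1<\theta_2$ be the two positive numbers with sum $1/6$ and product $1/180$. Set
\[
\Psi=y^3,\qquad\Omega=y^3-3\theta_1\big(yy''-(y')^2\big),
\]
and let $\Psi_g$ and $\Omega_g$ be their coefficients of $x^{(3-11g)/5}$. Thus $\Psi_0=\Omega_0=1$. Since $\Psi''=3y^2y''+6y(y')^2$ and $(yy''-(y')^2)''=yy^{(4)}-(y'')^2$, we have
\begin{equation}\label{eq:pos}
\begin{aligned}
\Omega&=\frac{\widehat\chi}{60}+\theta_2\frac{\Omega''}y-(6\theta_2-3\theta_1)(y')^2-\frac{(y'')^2}{60y},\\
\Psi&=\Omega+\theta_1\frac{\Psi''}y-9\theta_1(y')^2 .
\end{aligned}
\end{equation}

We prove by induction on $g\ge1$ that $\Omega_g\le0$ and $\Psi_g<0$. Assume that this holds for the indices $1,\dots,g-1$. The expansion of $1-(1-z)^{1/3}$ has positive coefficients, so $y=\Psi^{1/3}$ satisfies $y_{h,0}<0$ for $1\le h<g$. Hence $1/y$ has non-negative coefficients up to index $g-1$.

The functions $x^{1/5}$, $x^{3/5}$ and $-x^{-r}$, for $r>0$, are all increasing and concave. So, up to index $g-1$, the coefficients of $y'$ are positive, and those of $-y''$, $-\Omega''$ and $-\Psi''$ are non-negative. In~\eqref{eq:pos}, the coefficient of $x^{(3-11g)/5}$ in each term containing derivatives involves only these coefficients. The first line gives $\Omega_g\le0$, and the second gives $\Psi_g<0$. This completes the induction, and shows that $y_{g,0}<0$.
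\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:off}]
Let $r=((2d+1)g-1)/d$ and $\zeta=w/w_*$. By definition of $F_g$,
\begin{equation}\label{eq:coef}
[\zeta^{n-2g}]F_g''=\frac{(n+2-2g)(n+1-2g)}{6n}\,w_*^{-2g}\left(\frac{w_*}{\lambda^3}\right)^nZ_{g,n}(\nu).
\end{equation}

For $d=2$, Lemmas~\ref{lem:cont} and~\ref{lem:sing} and the transfer theorem~\cite[Ch.~VI]{FS} show that the left-hand side is equivalent to $(\gamma/w_*)^{2g}\gamma^{-r}n^{r-1}\kappa^gc_g$. We have $2g-r=(1-g)/d$ and $r-2=(2d+1)(g-1)/d$. This proves Theorem~\ref{thm:off}, with $\mu_\nu=\lambda^3/w_*$ and $\gamma_\nu=\gamma$.

For $d=5$, the series $\sum_ky_{g,k}t^k$ has a positive radius of convergence by Lemma~\ref{lem:sing}, so $\Theta_g$ is entire. Let $t$ range over a compact set, and take $\nu=\nu(t_n)$. Choose $K$ so large that $|t_n|\le c|x|^{2/5}$ whenever $|1-\zeta|\ge K/n$.

Apply Cauchy's formula on the boundary of the indented disc, modified so as to go round $\zeta=1$ along the circle $|1-\zeta|=K/n$. We saw in the proof of Lemma~\ref{lem:sing} that $F_g''$ is analytic on and inside this contour. The part of the contour at a fixed distance from $1$ gives an exponentially small contribution. So does $H_g$, since its contour can be moved across $\zeta=1$.

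On the remaining part, put $\zeta=1-\xi/n$. Then $x=\gamma\xi/n$, and $t_nx^{-2/5}\to t\,\xi^{-2/5}$. By dominated convergence, uniformly in $t$,
\[
[\zeta^{n-2g}]F_g''=-\left(\frac\gamma{w_*}\right)^{2g}\gamma^{-r}n^{r-1}\left(\frac1{2\pi\mathrm i}\int e^{\xi}\,\xi^{-r}\,U_g(0,t\xi^{-2/5})\,d\xi+o(1)\right),
\]
where the integral is over a Hankel contour in $|\xi|\ge K$. Integrating term by term, we find that the expression in parentheses tends to $-\Theta_g(t)$. With~\eqref{eq:coef}, this is the announced limit.

Finally, $\Theta_0(0)=-1/\Gamma(-1/5)>0$, and $\Theta_g(0)>0$ for $g\ge1$ by Lemma~\ref{lem:pos}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zeros}]
We have $\Theta_g(0)\ne0$, and the derivative of $\nu(t)$ at $0$ is non-zero. By Theorem~\ref{thm:main} and Hurwitz's theorem, it suffices to prove that $\Theta_g$ has a zero.

Let $y_g(x,t)=\sum_ky_{g,k}t^kx^{(1-11g-2k)/5}$. By~\eqref{eq:string}, $y_0^5-t^2y_0/80=x$, and $y_g$ is a polynomial in $y_0$, $t$ and $1/(400y_0^4-t^2)$. In particular, $y_g(1,t)$ is algebraic in $t$. If it were entire, it would be a polynomial.

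For $g=0$, this polynomial would divide $1$, and no constant solves the equation. For $g\ge1$, the function $y_g(x,1)$ would be a finite sum of negative powers of $x$, and this sum is non-zero by Lemma~\ref{lem:pos}. It would thus be unbounded near $x=0$. But at $x=0$, all branches of $y_0(x,1)$ have $400y_0^4\in\{0,5\}$, so that all branches of $y_g(x,1)$ are bounded.

Hence $\limsup_k|y_{g,k}|^{1/k}$ is positive and finite. By Stirling's formula, $\Theta_g$ has order $5/2$. An entire function of non-integer order has infinitely many zeros.
\end{proof}

\section{Final comments}

\paragraph{\bf Some checks.}
The critical radius $105/(4\lambda^3)$ is the value given in~\cite[Prop.~16]{BMN}. At $\nu=0$, the system~\eqref{eq:AB} gives $K_1'=12z^2+336z^3+\cdots$, in agreement with~\cite[Cor.~2]{BMN}. Still at $\nu=0$, Proposition~\ref{prop:system} gives $Z_{1,2}=162$. Indeed, the only cubic graph on four vertices with a proper $3$-colouring is the $4$-cycle with two opposite edges doubled. It has $18$ such colourings and $9$ rooted embeddings in the torus.

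\medskip
\paragraph{\bf The $\boldsymbol{D_4}$ hierarchy.}
We expect~\eqref{eq:string} to be the colour-symmetric case of the $D_4$ string equation proposed in~\cite{DFK}, up to normalization. We have not carried out this comparison, and none of our statements depends on it.

\medskip
\paragraph{\bf Open questions.}
Theorem~\ref{thm:main} shows that $\Theta_g(t)\ge0$ for real $t$, but we have proved strict positivity only near $t=0$. Our results concern each fixed genus; a limit theorem for the matrix integral itself, as in~\cite{DHL}, would require other tools. In positive genus, duality no longer identifies our model with the Potts model on the \emph{vertices} of triangulations, and we conjecture that the latter has the same functions $\Theta_g$, up to normalization. Finally, the system~\eqref{eq:AB} is short enough to suggest an interpretation in terms of trees, of the kind asked for in~\cite{BMN}.

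\begin{thebibliography}{99}
\bibitem{AN} W. Ahmed and J. Naskar. Resolvent reconstruction of minimal strings beyond KdV II: D series models. arXiv:2611.32150.
\bibitem{BC} E. A. Bender and E. R. Canfield. The asymptotic number of rooted maps on a surface. \emph{J. Combin. Theory Ser. A}, 43, 1986.
\bibitem{BGR} E. A. Bender, Z. Gao and L. B. Richmond. The map asymptotics constant $t_g$. \emph{Electron. J. Combin.}, 15, 2008.
\bibitem{BeBM} O. Bernardi and M. Bousquet-M\'elou. Counting colored planar maps: algebraicity results. \emph{J. Combin. Theory Ser. B}, 101, 2011.
\bibitem{BIZ} D. Bessis, C. Itzykson and J.-B. Zuber. Quantum field theory techniques in graphical enumeration. \emph{Adv. Appl. Math.}, 1, 1980.
\bibitem{BE} G. Borot and B. Eynard. Enumeration of maps with self-avoiding loops and the $O(n)$ model on random lattices of all topologies. \emph{J. Stat. Mech.}, 2011.
\bibitem{BGF} G. Borot and E. Garcia-Failde. Nesting statistics in the $O(n)$ loop model on random maps of arbitrary topologies. arXiv:1609.02074.
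\bibitem{BMCL} M. Bousquet-M\'elou, A. Carrance and B. Louf. The Ising model on cubic maps: arbitrary genus. arXiv:2504.00768.
\bibitem{BMN} M. Bousquet-M\'elou and H. Notarantonio. The 3-state Potts model on planar triangulations: explicit algebraic solution. arXiv:2510.08414.
\bibitem{dB} N. G. de Bruijn. On some multiple integrals involving determinants. \emph{J. Indian Math. Soc.}, 19, 1955.
\bibitem{CM} J. Cheng and T. Milanov. Hirota quadratic equations for the Gromov--Witten invariants of $\mathbb P^1_{n-2,2,2}$. arXiv:1910.03150.
\bibitem{Daul} J.-M. Daul. $Q$-states Potts model on a random planar lattice. arXiv:hep-th/9502014.
\bibitem{DGZ} P. Di Francesco, P. Ginsparg and J. Zinn-Justin. 2D gravity and random matrices. \emph{Phys. Rep.}, 254, 1995.
\bibitem{DFK} P. Di Francesco and D. Kutasov. Unitary minimal models coupled to 2D quantum gravity. \emph{Nucl. Phys. B}, 342, 1990.
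\bibitem{DHL} M. Duits, N. Hayford and S.-Y. Lee. The Ising model coupled to 2D gravity: critical partition function. arXiv:2606.27125.
\bibitem{EB} B. Eynard and G. Bonnet. The Potts-$q$ random matrix model: loop equations, critical exponents, and rational case. \emph{Phys. Lett. B}, 463, 1999.
\bibitem{FS} P. Flajolet and R. Sedgewick. \emph{Analytic Combinatorics}. Cambridge University Press, 2009.
\bibitem{HIT} R. Hirota, M. Iwao and S. Tsujimoto. Soliton equations exhibiting Pfaffian solutions. \emph{Glasgow Math. J.}, 43A, 2001.
\bibitem{IOTZ} M. Ishikawa, S. Okada, H. Tagawa and J. Zeng. Generalizations of Cauchy's determinant and Schur's Pfaffian. \emph{Adv. Appl. Math.}, 36, 2006.
\bibitem{IZ} C. Itzykson and J.-B. Zuber. The planar approximation II. \emph{J. Math. Phys.}, 21, 1980.
\bibitem{KvdL} V. Kac and J. van de Leur. The geometry of spinors and the multicomponent BKP and DKP hierarchies. In \emph{The Bispectral Problem}, Amer. Math. Soc., 1998.
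\bibitem{KPZ} V. Knizhnik, A. Polyakov and A. Zamolodchikov. Fractal structure of 2D quantum gravity. \emph{Mod. Phys. Lett. A}, 3, 1988.
\bibitem{Knuth} D. E. Knuth. Overlapping Pfaffians. \emph{Electron. J. Combin.}, 3(2), 1996.
\bibitem{MST} T. Milanov, Y. Shen and H.-H. Tseng. Gromov--Witten theory of Fano orbifold curves, Gamma integral structures and ADE-Toda hierarchies. \emph{Geom. Topol.}, 20, 2016.
\bibitem{Okada} S. Okada. Applications of minor summation formulas to rectangular-shaped representations of classical groups. \emph{J. Algebra}, 205, 1998.
\bibitem{ZJ} P. Zinn-Justin. The dilute Potts model on random surfaces. \emph{J. Stat. Phys.}, 98, 2000.
\end{thebibliography}
\end{document}
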